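# The sharp restricted isometry threshold for random circulant and block diagonal matrices

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that a partial random circulant matrix with $N$ columns and any prescribed set of $m$ rows has the restricted isometry property of order $s$ once
$$m\gtrsim s(\log N+\log s\,\log\log s).$$
The best previous bound was $s\log^2s\log^2N$. For consecutive rows we prove a matching lower bound, so the iterated logarithm is necessary. For randomly chosen rows it can be removed. We obtain the same sharp threshold for block diagonal matrices, and a sharp general bound for all isotropic matrices that depend linearly on a subgaussian vector.

## 1. Results

The restricted isometry constant $\delta_s(X)$ is the supremum of $|\|Xx\|_2^2-1|$ over $s$-sparse unit vectors. Any $m\times N$ matrix with $\delta_s\le1/2$, $s\ge2$, satisfies [6, Ch. 10]
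$$m\ge cs\log(eN/s).\tag{1}$$
Matrices with independent subgaussian entries attain this order. A basic question is how many more rows structured random matrices need.

Throughout, $\xi$ has independent real coordinates with mean zero, variance one and subgaussian norm at most $K$. Given an abelian group $G$ of order $N$ and $\Omega\subset G$ of size $m$, the *partial random circulant matrix* is
$$X=m^{-1/2}(\xi_{\omega-j})_{\omega\in\Omega,\,j\in G}.$$

### Previous results

We quote bounds at fixed distortion.

* For prescribed $\Omega\subset\mathbb Z_N$, Krahmer, Mendelson and Rauhut [10] proved that $m\gtrsim s\log^2s\log^2N$ suffices. They proved the same bound for random Gabor systems.
* For random $\Omega$ and bounded $\xi$, Huang, Pang and Xu [8] obtained $s\log^2s\log N$. For random $\Omega$ and $s\lesssim\sqrt{N/\log N}$, Mendelson, Rauhut and Ward [12] obtained the weaker null space property at the optimal order (1). They left open whether the extra logarithms can be removed for larger $s$.
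* For block diagonal matrices with coherence $\mu$, Eftekhari, Yap, Rozell and Wakin [5] obtained $\mu^2s\log^2s\log^2N$. Koep, Behboodi and Mathar [9] extended this to group sparsity and asked whether logarithmic factors can be removed.
* For the different model of randomly sampled rows of a flat orthogonal matrix, Burstein, Iosevich and Krause [4] recently obtained $s\log s\log(eN/s)$. This improves on Haviv and Regev [7] and matches the Walsh lower bound of [3].

### New results

Let $N\ge3$, $1\le s\le N$ and $0<\delta<1$. Put
$$\mathcal L(s)=\log N+\log(3s)\log\log(3s),\qquad c_\delta=\delta^{-2}\log^3(2/\delta).$$

**Theorem 1 (circulant matrices).**

(a) For every $G$ and $\Omega$, if $m\ge C_Kc_\delta\,s\,\mathcal L(s)$, then $\delta_s(X)\le\delta$ with probability at least $1-1/N$.

(b) Let $G=\mathbb Z_N$, $\Omega=\{0,\dots,m-1\}$, and let $\xi$ be Gaussian or Rademacher. If $s\ge2$ and $m\le c\,s\,\mathcal L(s)$, then $\delta_s(X)>1/2$ with probability $1-o(1)$ as $m\to\infty$, uniformly in $s,N$.

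(c) If $\Omega$ is a uniformly random $m$-subset, independent of $\xi$, and
$$C_Kc_\delta\,s\log N\le m\le N/\log^2N,$$
then $\delta_s(X)\le\delta$ with probability at least $1-1/N$.

Thus every row set attains the optimal order (1) for $s\le N^{1/\log\log N}$. Random row sets attain it for $s\le N^{1-\varepsilon}$, with $O(N\log N)$ multiplication time. The fast optimal constructions in [1, 2] require $s\lesssim\sqrt N$.

**Theorem 2 (block diagonal matrices).** Let $\Psi$ be an $N\times N$ unitary matrix with equal row blocks $\Psi_1,\dots,\Psi_L$, and put $\mu^2=L\max_{l,j}\|\Psi_le_j\|_2^2$. Let
$$X=(L/m)^{1/2}\operatorname{diag}(\Phi_1,\dots,\Phi_L)\Psi,$$
where the $\Phi_l$ have size $(m/L)\times(N/L)$ and their entries are distinct coordinates of $\xi$. If
$$m\ge C_Kc_\delta\,\mu^2s\,\mathcal L(\mu^2s),$$
then $\delta_s(X)\le\delta$ with probability at least $1-1/N$. At fixed $\delta$ this is sharp for the Walsh basis, where $\mu=1$, with one Gaussian row per block.

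Our $\mu$ is at most the coherence used in [5]. For vectors supported on $k$ groups of size at most $g$ in the Fourier basis, Theorem 2 requires $O(kg\,\mathcal L(kg))$ rows in total. For $L\ge g$, the bound of [9] is at least of order $kg^2\log N\log^3k$.

**Theorem 3 (all linear ensembles).** Let $X=[A_1\xi,\dots,A_N\xi]$ have $m$ rows, where the $A_j$ are deterministic real or complex matrices. Suppose $\mathbb EX^*X=I$ and $\|A_j\|\le\mu/\sqrt m$. If
$$m\ge C_K\delta^{-2}\log(2/\delta)\,\mu^2s\log(2m)\log(eN/s),$$
then $\delta_s(X)\le\delta$ with probability at least $1-1/N$.

Theorem 3 covers block diagonal matrices with one repeated block. It also covers the Gabor system on an abelian group of order $m$, whose $m^2$ columns are $m^{-1/2}(\chi(t)\xi_{t-a})_t$, for shifts $a$ and characters $\chi$. There it gives $m\gtrsim s\log^2m$, which we show is sharp on $\mathbb F_2^n$.

We do not claim optimal dependence on $\delta$. Our lower bounds concern restricted isometry, not the weaker null space property.

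### Method

The argument of [10] bounds a sum $\sum_n2^{n/2}\Delta_n$ of operator norm diameters. We show that it suffices to bound $(\sum_n2^n\Delta_n^2)^{1/2}$, and we bound this by a weighted relative entropy. Sharing one entropy budget among all scales is also central to [4], and sharing the energy among scales goes back to [7]. Those works decompose the scalar values of sampled rows into level sets. Here we use a martingale decomposition adapted to singular subspaces.

Standard Gaussian and Rademacher inequalities are used by name; see [11, 13]. The norm $\|\cdot\|$ is the Euclidean or operator norm, and $\lesssim$ hides absolute constants.

## 2. Two propositions imply the upper bounds

Let $A_1,\dots,A_N$ be real matrices with $m\ge8$ rows and $\|A_j\|\le1$. Put
$$A_x=\sum_jx_jA_j,\qquad \ell=\log m,\qquad T_s=\{x\in\mathbb R^N:\|x\|_1\le1,\ \|x\|^2\le1/s\}.$$
We use two optional conditions.

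**(B)** We have $\|\sum_jA_j^{\top}A_j\|\le B$. Moreover, if $a$ is a row of any $A_i$, then each vector $A_ja$ has at most one nonzero entry.

**(C)** There are a complex matrix $R$ with $\|R\|\le1$ and positive semidefinite quadratic forms $\varphi_t$, each at most $1$ on the coordinate vectors, such that
$$\|A_x^{\top}y\|^2=\sum_t|(Ry)_t|^2\varphi_t(x).$$

A sequence $(\mathcal G_n)_{n\ge0}$ of successively finer partitions is *admissible* if $\log|\mathcal G_n|\lesssim2^n$. For partitions of a set of vectors, $\Delta_n(x)$ denotes the diameter of the cell containing $x$ in the distance $\|A_x-A_{x'}\|$.

**Proposition 4.** Every finite $T\subset T_s$ has an admissible sequence with
$$\sup_{x\in T}\sum_n2^n\Delta_n(x)^2\lesssim\Gamma^2,\tag{2}$$
where one may take:

(a) $\Gamma^2=\ell\log(eN/s)$ in general;

(b) $\Gamma^2=\log N+\ell\log(\ell+B/s)$ under (B);

(c) $\Gamma^2=\log N$ if $A_j\xi=(\xi_{\omega-j})_{\omega\in\Omega}$, provided that $|\sum_{\omega\in\Omega}\chi(\omega)|^2\lesssim m\log N$ for all nontrivial characters $\chi$, and
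$$\log^{16}N\le s\le m\le\min(s\log^2N,\ N/\log^2N).$$

**Proposition 5.** Suppose (2) holds for every finite $T\subset T_s$. Let $\Lambda\ge\Gamma+\sqrt{\ell\log(eN/s)}$, or, under (C), only $\Lambda\ge\Gamma+\sqrt{\log N}$. Let $F\ge\max(\Lambda,\sup_{T_s}\|A_x\|_F)$ and $u\ge1$. Then, with probability at least $1-e^{-u}$,
$$\sup_{x\in T_s}\big|\|A_x\xi\|^2-\|A_x\|_F^2\big|\le C_K(F\eta+\eta^2),\qquad \eta=\Lambda\sqrt{\log(2F/\Lambda)}+\sqrt u.$$

In the following deductions we take $u=\log(2N)$. Note that $x/\sqrt s\in T_s$ for every $s$-sparse unit vector $x$.

**Proof of Theorem 1(a) and the upper bound in Theorem 2.** For $A_j\xi=(\xi_{\omega-j})_\omega$, the matrix $A_j^{\top}A_j$ is the coordinate projection onto $\Omega-j$. So (B) holds with $B=m$. Parseval's identity gives
$$\|A_x^{\top}y\|^2=N^{-1}\sum_\chi|\hat y(\chi)|^2|\hat x(\chi)|^2,$$
which is (C). Also $\|A_x\|_F^2=m\|x\|^2$. Set $\mu=1$ in this case.

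For real $\Psi$, let $A_x\xi=(\sqrt L/\mu)(\Phi_l\Psi_lx)_l$. The rows of this random matrix are independent. Hence (B) holds with $B=L/\mu^2$, (C) holds with $R=I$, and $\|A_x\|_F^2\le m\|x\|^2/\mu^2$. This uses only $\|\Psi\|\le1$ and the bound on $\|\Psi_le_j\|$. For complex $\Psi$ we therefore treat the two real maps $(\Re x,\Im x)\mapsto\Re\Psi x$ and $(\Re x,\Im x)\mapsto\Im\Psi x$, with parameters $2N,2s$, and add the errors.

Write $s'=\mu^2s$, $\mathcal L=\mathcal L(s')$ and $F^2=m/s'=z\mathcal L$, with $z\ge1$. Then $B/s\le z\mathcal L$ and $\ell=\log s'+\log(z\mathcal L)$. With $a=\log(3s')$,
$$a\log(e\mathcal L)=a\log a+a\log(e\mathcal L/a)\le2\mathcal L.$$
Thus Proposition 4(b) allows $\Lambda^2=C\mathcal L\log^2(ez)$. For large $z$, Proposition 5 gives
$$\delta_s\le C_Kz^{-1/2}\log^{3/2}(ez).$$
This is at most $\delta$ when $z\ge C_K'c_\delta$. ∎

**Proof of Theorem 1(c).** If $s<\log^{16}N$, part (a) applies. Otherwise put $z=m/(s\log N)$. If $z\ge\log N$, Proposition 4(b) gives $\Gamma^2\lesssim\log N\log(ez)$. If $z<\log N$, use Proposition 4(c). Its character bound holds with probability at least $1-1/(2N)$, by Hoeffding's inequality for sampling without replacement. In both cases conclude as above, with $\log N$ in place of $\mathcal L$. ∎

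**Proof of Theorem 3.** Rescale by $\sqrt m/\mu$ and identify $\mathbb C$ with $\mathbb R^2$, which doubles $m,N,s$. Apply Propositions 4(a) and 5 with $F^2=m/(\mu^2s)$. ∎

## 3. A partition lemma

The following version of Talagrand's partition scheme [13] allows the metric to change with the level. Its proof follows van Handel's interpolation method [16].

**Lemma 6.** Let $\gamma\in\{1,2\}$ and let $c>0$ be an absolute constant. Let $(\mathcal F_n)$ be admissible on a finite set, with a pseudometric $\rho_n\le2^{n+1}$ on each cell of $\mathcal F_n$. Let $G_n(\omega,r)\ge0$ be nondecreasing in $r\ge0$, and let $v_n(\omega),e_n(\omega)\ge0$. With $G_{-1}=\rho_{-1}=0$, assume:

1. $G_n(\omega,r)\le G_{n-1}(\omega,r)+v_n(\omega)$.
2. $\rho_n(\omega,\omega')\le\rho_{n-1}(\omega,\omega')+e_n(\omega)+e_n(\omega')$ within each cell of $\mathcal F_n$.
3. Whenever $M=2^{2^{n+2}}$ points $\omega_i$ of one cell have pairwise $\rho_n$-distances in $[\sigma,D]$, with $\sigma>0$, some $i$ satisfies
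$$G_n(\omega_i,2D)\ge G_n(\omega_i,c\sigma)+c(2^{n/2}\sigma)^\gamma.$$

Then there is an admissible refinement $(\mathcal B_n)$ whose $\rho_n$-diameters $D_n(\omega)$ satisfy, at every point,
$$\sum_n(2^{n/2}D_n)^\gamma\lesssim1+\sum_nv_n+\sum_n(2^{n/2}e_n)^\gamma.$$

*Proof.* Put $a=c/(2\cdot32^\gamma)$ and
$$U_n(\omega)=\sup_{r\ge0}\big[G_n(\omega,r)-a(2^{n/2}r)^\gamma\big]\ge0.$$
Choose $r_n(\omega)$ attaining the supremum to within $\varepsilon_n=c2^{-n}/4$. Assumption 1 gives
$$a(1-2^{-\gamma/2})(2^{n/2}r_n)^\gamma\le U_{n-1}-U_n+v_n+\varepsilon_n.$$
Hence $\sum_n(2^{n/2}r_n)^\gamma\lesssim1+\sum_nv_n$.

Let $S$ be a subset of a cell of $\mathcal F_n$, with $\rho_n$-diameter $D$. Put
$$\sigma=D/16+c^{-1}\max_Sr_n+2^{-n}.$$
If $S$ had $M$ points at mutual distance at least $\sigma$, assumption 3 would give
$$U_n(\omega_i)\ge U_n(\omega_i)-\varepsilon_n+\tfrac c2(2^{n/2}\sigma)^\gamma>U_n(\omega_i).$$
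So $S$ splits into fewer than $M$ sets of diameter at most $2\sigma$.

To build $\mathcal B_n$, start from the common refinement of $\mathcal B_{n-1}$ and $\mathcal F_n$. Split it according to the dyadic interval containing $r_n+e_n$, using one class for values at most $2^{-n}$ and one for values above $2^n$. Then split each piece as in the previous paragraph. The resulting sequence is admissible, and assumption 2 gives
$$D_n\le D_{n-1}/8+C(r_n+e_n+2^{-n}).$$
In the top class this follows instead from $\rho_n\le2^{n+1}$. Multiply by $2^{n/2}$ and take $\ell_\gamma$ norms. ∎

## 4. Estimating a matrix from samples

In this section all matrices in a sum have the same size, and their smaller dimension is at most $m$. We first adapt the integration by parts proof of the noncommutative Khintchine inequality (see [15]) to unequal variances.

**Lemma 7.** For independent standard Gaussians $g_i$ and $2\le Q\le m$,
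$$\mathbb E\Big\|\sum_ig_iB_i\Big\|^2\lesssim\frac{\ell}{\log Q}\,S,\qquad S=\Big\|\sum_iB_iB_i^{\top}\Big\|+Q\Big\|\sum_iB_i^{\top}B_i\Big\|.$$

*Proof.* Pad with zeros to make the matrices square. Let $Y=\sum g_iB_i$ have singular values $s_k$ and singular vectors $u_k,v_k$. For $p=\lceil\ell\rceil$, put
$$b^i_{kl}=u_k^{\top}B_iv_l,\qquad w_{kl}=\sum_i(b^i_{kl})^2,\qquad z_k=s_k^{2p-2}.$$
The row sums of $w$ are at most $S$, and its column sums are at most $S/Q$.

Gaussian integration by parts writes $\mathbb E\operatorname{tr}(YY^{\top})^p$ as the expectation of a sum of $2p-1$ terms. With $\theta=j/(2p-2)$ and $0\le j\le2p-2$, these are
$$\sum_{k,l}w_{kl}z_k^{1-\theta}z_l^\theta\quad(j\text{ even}),\qquad \sum_{i,k,l}b^i_{kl}b^i_{lk}z_k^{1-\theta}z_l^\theta\quad(j\text{ odd}).$$
By Hölder's inequality, an even term is at most $SQ^{-\theta}\sum z_k$. For $\theta\le1/2$, an odd term is at most
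$$\Big(\sum w_{lk}z_k\Big)^{1/2}\Big(\sum w_{kl}z_k^{1-2\theta}z_l^{2\theta}\Big)^{1/2}\le SQ^{-\theta}\sum z_k.$$
The odd terms are symmetric under $\theta\mapsto1-\theta$. Summing the geometric series gives
$$\mathbb E\operatorname{tr}(YY^{\top})^p\lesssim S(1+p/\log Q)\,\mathbb E\operatorname{tr}(YY^{\top})^{p-1}.$$
Since $Y$ has rank at most $m$, the last expectation is at most $m^{1/p}(\mathbb E\operatorname{tr}(YY^{\top})^p)^{1-1/p}$. The lemma follows. ∎

For $q\ge0$ put $C_q=\sum_jq_jA_j^{\top}A_j$. Cauchy–Schwarz gives
$$\|A_q\|^2\le\|q\|_1\|C_q\|.\tag{3}$$
The next lemma is a form of Maurey's empirical method. We write $z|_J$ for $z$ with its coordinates outside $J$ set to zero.

**Lemma 8.** Let $q\ge0$ with $b=\|q\|_1\le1$. Let $Y_j\sim\mathrm{Poisson}(\tau q_j)$ be independent, with $\tau>0$. For nested sets $J_k$, put $|z|=\max_k\|A_{z|_{J_k}}\|$.

(a) The estimator $\hat q=Y/\tau$ satisfies $\mathbb E|\hat q-q|^2\lesssim\ell/\tau$.

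(b) Suppose $\|C_q\|\le3/L$ with $4\le L\le m$. Set $\hat q=Y/\tau$ if $\tau\ge L$, and $\hat q=0$ otherwise. Then
$$\mathbb E|\hat q-q|^2\lesssim\frac{\ell}{\tau\log L}\Big(b+\frac\ell{\sqrt L}\Big).$$

*Proof.* If $Y'$ is an independent copy of $Y$, then $Y_j-Y_j'$ is a sum of $Z_j\sim\mathrm{Poisson}(2\tau q_j)$ independent signs. Symmetrization, Lévy's maximal inequality, comparison of signs with Gaussians, and Lemma 7 give
$$\mathbb E|Y/\tau-q|^2\lesssim\frac{\ell}{\tau^2\log Q}\big(\tau b+Q\,\mathbb E\|C_Z\|\big).$$
For (a), take $Q=2$ and use $\|C_Z\|\le\sum Z_j$.

In (b), the case $\tau<L$ follows from (3). Otherwise we use the inequality
$$\mathbb E\operatorname{tr}e^{\sum H_j}\le\operatorname{tr}\exp\Big(\sum\log\mathbb Ee^{H_j}\Big)$$
for independent symmetric random matrices [14, Lemma 3.4]. For $0\preceq H\preceq I$,
$$\log\mathbb Ee^{Z_jH}=2\tau q_j(e^H-I)\preceq4\tau q_jH.$$
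Since $\operatorname{tr}C_q\le m$, it follows that
$$\mathbb Ee^{\|C_Z\|}\le1+\operatorname{tr}(e^{4\tau C_q}-I)\le1+4\tau m\,e^{12\tau/L}.$$
Thus $\mathbb E\|C_Z\|\lesssim\tau/L+\ell\lesssim\tau\ell/L$. Take $Q=\sqrt L$. ∎

## 5. Proof of Proposition 4

Set $A_{N+j}=-A_j$, and represent $x$ by $p=(x^+,x^-)\in\mathbb R_+^{2N}$. Then $A_p=A_x$, $\|p\|_1\le1$ and $\|p\|^2\le1/s$. We prove (b) first.

**Step 1: greedy selection of correlated columns.** Let $a_\alpha$, $\alpha\in[m]\times[2N]$, be the rows of the $A_j$. Let $j(\beta)$ be the index of the matrix containing $a_\beta$. The nonzero eigenvalues of $C_q$ are those of $(\langle a_\alpha,a_\beta\rangle q_{j(\beta)})_{\alpha,\beta}$. Bounding them by absolute row sums and using (B), we get
$$\|C_q\|\le\max_\alpha\sum_jq_j\|A_ja_\alpha\|,\qquad\sum_j\|A_ja_\alpha\|^2\le2B.$$

Put $J_0=\emptyset$. For $k=1,\dots,m$, choose $\alpha_k$ maximizing $\sum_{j\notin J_{k-1}}p_j\|A_ja_\alpha\|$, and set
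$$I_k=\{j\notin J_{k-1}:\|A_ja_{\alpha_k}\|>k^{-2}\},\qquad J_k=J_{k-1}\cup I_k.$$
Put $J_{m+1}=[2N]$. Let $c_k=\|C_q\|$ for $q=p|_{J_{k-1}^c}$, with $c_k=0$ for $k>m+1$.

For $k\le m$ we have $|I_k|\le2Bk^4$ and $c_k\le\sum_{j\in I_k}p_j+k^{-2}$. Since $(c_k)$ is nonincreasing,
$$\sum_{k\le m}c_k\le3,\qquad c_{k+1}\le3/k.\tag{4}$$

**Step 2: a weighted entropy.** Put $L_1=\lceil\ell^2+B/s\rceil$ and $L_{a+1}=L_a^2$. Let
$$\nu=\max(1,\#\{a:L_a<m\})\lesssim\log\ell.$$
Divide the indices into the following sets, with weights $\kappa_j$.

* $E_0=J_{\min(L_1,m)}$ has weight $\ell$.
* For $a\ge1$ with $L_a<m$, the set $E_a=J_{\min(L_{a+1},m)}\setminus J_{L_a}$ has weight $\nu\ell/\log L_a$.
* $E_*=J_m^c$ has weight $1$. Put $L_*=m$.

Let $u_j=1/(Bk^6)$ on $I_k$, and $u_j=1/N$ on $E_*$. Then $\sum u_j\lesssim1$. Write
$$\psi(a|b)=a\log(a/b)-a+b\ge0$$
for the relative entropy between Poisson laws of means $a$ and $b$. Since $p_j\log(sp_j)\le sp_j^2$,
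$$\sum_j\kappa_j\psi(p_j|u_j)\lesssim\max_j\kappa_j\Big(1+\log_+\frac1{su_j}\Big)\lesssim\ell\log L_1+\nu\ell+\log N\lesssim\Gamma^2.\tag{5}$$

**Step 3: the data for Lemma 6.** Put
$$k_{-1}=0,\qquad k_n=\min\big(m+1,\lfloor2^n/\log(mN)\rfloor\big),\qquad e_n=c_{k_{n-1}+1}^{1/2}.$$
By (4) and monotonicity,
$$\sum_n2^ne_n^2\lesssim\log(mN)\lesssim\Gamma^2.$$
Let $\mathcal F_n$ record the $\alpha_k$ for $k\le\min(k_n,m)$, and the dyadic intervals containing $e_i+2^{-i}$ for $i\le n$. This sequence is admissible. A cell of $\mathcal F_n$ determines
$$|z|_n=\max_{k\le k_n}\|A_{z|_{J_k}}\|,\qquad f_n(q)=\sum_{j\in J_{k_n}}\kappa_j\psi(q_j|u_j).$$
It also determines the compact convex set $\mathcal P_n$ of all $q\ge0$ such that $\|q\|_1\le1$ and
$$\|C_{q|_{E_a\cap J_{k_n}}}\|\le3/L_a\qquad\text{for all }a\ne0,\text{ including }a=*.$$
By (4), $p\in\mathcal P_n$. Define $\rho_n(p,p')=|p-p'|_n$ and
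$$G_n(p,r)=C\Gamma^2-\min\{f_n(q):q\in\mathcal P_n,\ |q-p|_n\le r\}.$$
By (5), $G_n\ge0$ for a suitable $C$. As $n$ grows, $f_n$ and $|\cdot|_n$ increase while $\mathcal P_n$ shrinks. So assumption 1 holds with $v_0=C\Gamma^2$ and $v_n=0$ for $n\ge1$. Assumption 2 follows from (3).

**Step 4: assumption 3 with $\gamma=2$.** Fix a cell of $\mathcal F_n$. For unknown $q\in\mathcal P_n$, observe independent variables $\mathrm{Poisson}(\tau\kappa_jq_j)$, $j\in J_{k_n}$. Apply Lemma 8(a) on $E_0$ and Lemma 8(b) on the other sets. With $b_a=\sum_{j\in E_a\cap J_{k_n}}q_j$, this gives an estimator satisfying
$$\mathbb E|\hat q-q|_n\lesssim\tau^{-1/2}\Big(1+\sum_{a\ge1}\sqrt{(b_a+\ell/\sqrt{L_a})/\nu}\Big)\lesssim\tau^{-1/2}.\tag{6}$$
The last step uses Cauchy–Schwarz over at most $\nu$ terms.

Let $p^1,\dots,p^M$ be as in assumption 3. Let $q^i$ be the minimizer defining $G_n(p^i,\sigma/4)$, and let $\bar q$ be the average of the $q^i$. The $q^i$ are $\sigma/2$-separated. For $\tau=C/\sigma^2$, (6) therefore identifies $i$ from the observations with probability at least $1/2$.

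By Fano's inequality, the mutual information between a uniform $i$ and the observations is at least $\frac12\log M-\log2\ge2^n\log2$. It is at most the average relative entropy to any fixed law. Hence
$$2^n\log2\le\frac\tau M\sum_i\sum_{j\in J_{k_n}}\kappa_j\psi(q^i_j|\bar q_j)=\tau\Big(\frac1M\sum_if_n(q^i)-f_n(\bar q)\Big).$$
So some $i$ has $f_n(q^i)-f_n(\bar q)\gtrsim2^n\sigma^2$. Since $\bar q\in\mathcal P_n$ and $|\bar q-p^i|_n\le2D$, assumption 3 holds.

Lemma 6 now gives $\sum2^nD_n^2\lesssim\Gamma^2$. By (3), $\Delta_n\le D_n+C(e_n+2^{-n})$. This proves (b).

**Parts (a) and (c).** Repeat Steps 3 and 4 without the greedy selection. Take $\mathcal F_n$ trivial, $|z|_n=\|A_z\|$, $e_0=1$, and $e_n=0$ for $n\ge1$. Use all indices, with $u_j=1/N$, a constant weight $\kappa$, and
$$\mathcal P_n=\{q\ge0:\|q\|_1\le1,\ \|q\|^2\le1/s\}.$$
Provided an estimator with error $O(\tau^{-1/2})$ exists as in (6), we obtain $\Gamma^2=\kappa\log(eN/s)$. Lemma 8(a) permits $\kappa=\ell$, which proves (a).

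For (c), we may assume that $N$ is large. Put $L=\min(N/m,s^{1/8})\ge\log^2N$. Given $q\in\mathcal P_n$, let $\tilde q_j$ be the sum of the weights of $A_j$ and $-A_j$, so that $\|\tilde q\|^2\le2/s$.

The matrix $C_q$ is diagonal, with entries $\phi(t)=\sum_j\tilde q_j1_\Omega(t+j)$ of mean at most $1/L$. By Parseval's identity and the character bound, the set $U=\{\phi>3/L\}$ satisfies
$$|U|\le CL^2(m/s)\log N\le\sqrt s.$$
Let $\Pi$ be the coordinate projection onto $U$. Lemma 8(b) applies to the matrices $A_j(I-\Pi)$. It also applies to the matrices $(A_j\Pi)^{\top}$, because
$$\Big\|\sum_jq_jA_j\Pi A_j^{\top}\Big\|=\max_{\omega\in\Omega}\sum_{t\in U}\tilde q_{\omega-t}\le\sqrt{2|U|/s}\le3/L.$$
The estimator is the same in both applications and does not depend on $U$. So $\kappa=\ell/\log L$ is permitted.

If $L=s^{1/8}$, then $\kappa\lesssim1$. If $L=N/m$, then $N/s\le L^2$. In both cases $\kappa\log(eN/s)\lesssim\log N$. ∎

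## 6. Proof of Proposition 5

It suffices to treat a finite $T\subset T_s$, with partitions $(\mathcal G_n)$ satisfying (2). Let $g$ be standard Gaussian, and put
$$Z(g)=\max_{x\in T}\Big|\sqrt{F^2+\|A_xg\|^2}-\sqrt{F^2+\|A_x\|_F^2}\Big|,\qquad h=\lceil4\log_2(2F/\Lambda)\rceil.$$
Write $Y=O_P(a)$ if $\mathbb P(Y>C(\varepsilon)a)\le\varepsilon$ for all $\varepsilon>0$, with a universal function $C$. We shall prove
$$Z=O_P(\Lambda\sqrt h).\tag{7}$$

Suppose random vectors $v_n$ and matrices $H_n$ each take at most $\exp(C2^n)$ values, depending arbitrarily on $g$. Union bounds, Gaussian tails and the Hanson–Wright inequality give
$$\sum_n|\langle v_n,g\rangle|\le O_P(1)\sum_n2^{n/2}\|v_n\|,\tag{8}$$
$$\sum_n|g^{\top}H_ng-\operatorname{tr}H_n|\le O_P(1)\sum_n\big(2^{n/2}\|H_n\|_F+2^n\|H_n\|\big).\tag{9}$$

### Step 1: decomposition

Let $x=x(g)$ be a measurable maximizer, and put $A=A_x$. View $\mathcal G_n$ as the $\sigma$-algebra generated by the cell of $x$. Set
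$$\pi_n=\mathbb E[A\mid\mathcal G_n],\qquad d_n=\pi_{n+1}-\pi_n.$$
Then $\pi_n=A$ for large $n$, and
$$\|A-\pi_n\|\le\Delta_n,\qquad\|d_n\|\le\Delta_n,\qquad\mathbb E\sum_n\|d_n\|_F^2\le F^2.$$

Let $Q_k$ be the orthogonal projection onto the span of:

* the first $2^n$ left singular vectors of $\pi_n$, for each $n\le k$;
* the first $\lfloor2^{(k+n)/2}\rfloor$ left singular vectors of $d_n$, for each $n<k$.

We use fixed full singular bases, so $Q_k=I$ once $2^k\ge m$. The $Q_k$ increase, are $\mathcal G_k$-measurable, and have rank at most $5\cdot2^k$. Moreover,
$$\|(I-Q_k)d_n\|\le2^{-(k+n)/4}\|d_n\|_F\qquad(k>n).\tag{10}$$

With $Q_{-1}=0$, write $A=M+\tilde A$, where
$$M=\pi_0+\sum_n(I-Q_n)d_n,\qquad\tilde A=\sum_nQ_nd_n=\sum_k(Q_k-Q_{k-1})(A-\pi_k).$$
The last expression and (2) give $\|\tilde A\|_F\lesssim\Lambda$. Therefore
$$Z\le\frac{|\|Mg\|^2-\|M\|_F^2|}{2F}+\|\tilde Ag\|+C\Lambda.\tag{11}$$

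### Step 2: the matrix $M$

Since $(I-Q_n)(I-Q_i)=I-Q_n$ for $i\le n$, we have $M^{\top}M=\pi_0^{\top}\pi_0+\sum_nH_n$, where
$$H_n=\pi_n^{\top}(I-Q_n)d_n+d_n^{\top}(I-Q_n)\pi_n+d_n^{\top}(I-Q_n)d_n.$$
Let $\sigma_k$ be the singular values of $A$, extended by zeros. Then $\sum_n2^n\sigma_{2^n}^2\le2F^2$.

The projection $I-Q_n$ annihilates the first $2^n$ singular terms of $\pi_n$. The $k$-th singular value of $\pi_n$ is at most $\sigma_k+\Delta_n$. Hence $(I-Q_n)\pi_n$ is the sum of a matrix of Frobenius norm at most
$$t_n=\Big(\sum_{2^n<k\le2^{n+h}}\sigma_k^2\Big)^{1/2}$$
and a matrix of operator norm at most $\sigma_{2^{n+h}}+\Delta_n$. It follows that
$$\|H_n\|_F\lesssim\Delta_nt_n+(\sigma_{2^{n+h}}+\Delta_n)\|d_n\|_F,\qquad\|H_n\|\lesssim(\sigma_{2^n}+\Delta_n)\Delta_n.$$
Also $\sum t_n^2\le hF^2$ and $\|\pi_0^{\top}\pi_0\|_F\le F$. By (9) and Cauchy–Schwarz,
$$|\|Mg\|^2-\|M\|_F^2|=O_P\big(\sqrt h\,\Lambda F+2^{-h/2}F^2\big)=O_P(\sqrt h\,\Lambda F).$$

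### Step 3: a martingale for the norming vector

Choose $y=y(g)$ from a fixed finite net of the unit sphere, so that $\|\tilde Ag\|\le2\langle y,\tilde Ag\rangle$. We build an admissible sequence $(\mathcal F_k)$, refining $(\mathcal G_k)$, on the finite set of values of $(x,y)$. Write
$$y_k=\mathbb E[y\mid\mathcal F_k],\qquad y_{-1}=0,\qquad z_k=y_k-y_{k-1}.$$

The ball of radius $2$ in dimension $r$ has a partition into at most $(k+1)C^{r+1}$ sets such that the set containing $v$ has diameter at most $\|v\|/4+8^{-k}$. This follows by covering each dyadic shell. Let $\mathcal F_k$ record $\mathcal F_{k-1}$, $\mathcal G_k$, and, for each $n\le k$, the set containing $Q_n(y-y_{k-1})$ in such a partition within the range of $Q_n$. This is admissible, and
$$\|Q_n(y-y_k)\|\le\tfrac14\|Q_n(y-y_{k-1})\|+8^{-k}\qquad(n\le k).$$
Put $b_n=\|z_n\|+8^{-n}$, so that $\mathbb E\sum b_n^2\lesssim1$. At $k=n$, substitute $y-y_{n-1}=(y-y_n)+z_n$ and rearrange. Iterating in $k$ then gives
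$$\|Q_n(y-y_k)\|\lesssim4^{n-k}b_n\qquad(n\le k).\tag{12}$$

Now write $\langle y,\tilde Ag\rangle=S_1-S_2+S_3$, where
$$S_1=\sum_n\langle Q_n(y-y_n),d_ng\rangle,\quad S_2=\sum_n\langle(I-Q_n)y_n,d_ng\rangle,\quad S_3=\sum_n\langle y_n,d_ng\rangle.$$

We have $S_1=\sum_k\langle\sum_{n<k}d_n^{\top}Q_nz_k,g\rangle$, and the $k$-th vector is $\mathcal F_k$-measurable. By (8) and (12),
$$|S_1|\le O_P(1)\sum_n2^{n/2}\Delta_nb_n=O_P(\Lambda).$$

For $S_2$, write $y_n=y-(y-y_{n+j})-(y_{n+j}-y_n)$. Orthogonality of the increments of $(Q_n)$, estimate (12), and orthogonality of martingale differences give
$$\mathbb E\sum_n\|(Q_{n+j}-Q_n)y_n\|^2\lesssim j\qquad(j\ge1).$$
Expand $I-Q_n=\sum_{i\ge0}(Q_{n+(i+1)h}-Q_{n+ih})$. Use $\|d_n\|\le\Delta_n$ for $i=0$, and (10) for $i\ge1$. Then
$$\mathbb E\sum_n2^{n/2}\|d_n^{\top}(I-Q_n)y_n\|\lesssim\Lambda\sqrt h+F\sum_{i\ge1}2^{-ih/4}\sqrt{(i+1)h}\lesssim\Lambda\sqrt h.$$
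By (8), $|S_2|=O_P(\Lambda\sqrt h)$.

It remains to show that $S_3=O_P(\Lambda)$. Summation by parts gives
$$S_3=\sum_k\langle z_k,(A-\pi_k)g\rangle.\tag{13}$$

### Step 4: $S_3$ in the general case

For a fixed unit vector $z$, the variables $\zeta_j=\langle z,A_jg\rangle$ are Gaussian with variance at most $1$. For $t>0$,
$$\sup_{x'\in T_s}\sum_jx_j'\zeta_j\le t+\Big(\frac1s\sum_j(|\zeta_j|-t)_+^2\Big)^{1/2}.$$
Taking $t=\sqrt{2\log(eN/s)}$ shows that the expected supremum is $O(\sqrt{\log(eN/s)})$.

Each cell of $\mathcal F_k$ fixes $z_k$, $\pi_k$ and a cell of $\mathcal G_k$. The supremum of $\langle z_k,(A_{x'}-\pi_k)g\rangle$ over that cell is $\Delta_k\|z_k\|$-Lipschitz in $g$. Gaussian concentration and a union bound over all cells give
$$S_3\le C\sqrt{\log(eN/s)}\sum_k\|z_k\|+O_P(1)\sum_k2^{k/2}\Delta_k\|z_k\|.$$
By (12), $\|z_k\|$ decays geometrically after level $\lceil\log_2m\rceil$. Thus $\sum\|z_k\|=O_P(\sqrt\ell)$, and $S_3=O_P(\Lambda)$.

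### Step 5: $S_3$ under (C)

Here we must avoid the factor $\sqrt\ell$. Put
$$w_n(t)=\max_{i\le n}|(Ry_i)_t|,\qquad|x'|_n^2=\sum_tw_n(t)^2\varphi_t(x'),$$
with $w_{-1}=0$. Doob's inequality, applied for each $t$, gives
$$\mathbb E\sup_n\|w_n\|^2\le4.$$
The seminorms $|\cdot|_n$ are increasing and $\mathcal F_n$-measurable. By (C),
$$\|A_{x'}^{\top}y_n\|\le|x'|_n\le|x'|_{n-1}+\|A_{x'}\|\,\|z_n\|.$$

We apply Lemma 6 with $\gamma=1$ to the values $\omega=(x,y)$. Take $\rho_n(\omega,\omega')=|x-x'|_n\le2\sqrt{n+1}$. Assumption 2 holds with $e_n=\Delta_n\|z_n\|$.

For a probability vector $p=(p',p'')$ on $[2N]$, put $x(p)=p'-p''$, and let $\mathrm{Ent}(p)$ be its entropy. Every point of $T_s$ has this form. For fixed $\omega$, let $\zeta_n$ be an auxiliary centered Gaussian linear form with variance $|\cdot|_n^2$. With $\beta=\sqrt{\log(2N)}$, define
$$G_n(\omega,r)=\mathbb E_\zeta\max\big\{\zeta_n(x(p))+\mathrm{Ent}(p)/\beta:\ |x(p)-x|_n\le r\big\}\ge0.$$

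*Assumption 1.* Write $\zeta_n=\zeta_{n-1}+\zeta'$ with $\zeta'$ independent. Its values $\zeta_j'$ on the $2N$ signed coordinate vectors have variance at most $\|w_n\|^2-\|w_{n-1}\|^2$.

Let $p^*$ be the maximizer at level $n-1$. The feasible set is convex. By first-order optimality, the level $n-1$ objective at any feasible $p$ is at most its maximum minus $\mathrm{KL}(p\|p^*)/\beta$. Also,
$$\zeta'(x(p))-\mathrm{KL}(p\|p^*)/\beta\le\beta^{-1}\log\sum_jp_j^*e^{\beta\zeta_j'}.$$
The feasible set shrinks at level $n$. By Jensen's inequality, assumption 1 therefore holds with
$$v_n=\tfrac\beta2\big(\|w_n\|^2-\|w_{n-1}\|^2\big)+\beta\,1_{n=0}.$$
For $n=0$ this is the same computation with $p^*$ uniform.

*Assumption 3.* Let $Y_i$ be the maximum of $\zeta_n(x(p)-x_i)+\mathrm{Ent}(p)/\beta$ over $|x(p)-x_i|_n\le c\sigma$. Its mean is $G_n(\omega_i,c\sigma)$, and it has Gaussian concentration with parameter $c\sigma$. The ball of radius $2D$ about any $x_i$ contains all these small balls. Sudakov's minoration gives
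$$G_n(\omega_i,2D)\ge\mathbb E\max_l\big(\zeta_n(x_l)+Y_l\big)\ge\min_lG_n(\omega_l,c\sigma)+(c_1-\sqrt2c)\,\sigma\sqrt{2^{n+2}\log2},$$
with an absolute $c_1>0$. Take $c$ small and $i$ attaining the minimum.

Lemma 6 yields an admissible refinement $(\mathcal B_n)$ with
$$\sum_n2^{n/2}D_n\lesssim\beta+\beta\sup_n\|w_n\|^2+\sum_n2^{n/2}\Delta_n\|z_n\|=O_P(\Lambda).$$
Choose a representative $(x',y')$ in each cell of $\mathcal B_n$, and put $B_n=A_{x'}$ on that cell. Then
$$\|B_n-\pi_n\|\le\Delta_n,\qquad\|(B_{n+1}-B_n)^{\top}y_n\|\le D_n.$$
By (13), summation by parts and (8),
$$S_3=\sum_n\langle y_n,(B_{n+1}-B_n)g\rangle+\sum_n\langle z_n,(B_n-\pi_n)g\rangle=O_P(\Lambda).$$
Together with (11), this proves (7) in both cases.

### Step 6: tails and subgaussian vectors

The function $Z$ is $1$-Lipschitz, and (7) bounds its median. Hence $\|Z\|_{L_{2u}}\lesssim\eta$. With suprema over $H=A_x^{\top}A_x$, $x\in T$, we get
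$$\big\|\sup|g^{\top}Hg-\operatorname{tr}H|\big\|_{L_u}\le\|Z(Z+3F)\|_{L_u}\lesssim F\eta+\eta^2.$$
Let $g'$ be an independent copy of $g$. Polarization with $(g\pm g')/\sqrt2$ gives the same bound for $\sup|g^{\top}Hg'|$. Averaging over common sign changes of $g,g'$ gives it for the diagonal part of $H$, and hence also for the off-diagonal part.

We pass to $\xi$ as in [10]. For the off-diagonal part, decouple, symmetrize, and apply the contraction principle to each of the two vectors. For the diagonal part $\sum_iH_{ii}(\xi_i^2-1)$, symmetrize and apply the contraction principle for dominated tails [11, Lemma 4.6]. It applies because
$$\mathbb P(\xi_i^2>t)\le C\,\mathbb P(C_K|g_ig_i'|>t).$$
Thus the same $L_u$ bound holds for $\xi$, up to a factor $C_K$. Markov's inequality completes the proof. ∎

## 7. Lower bounds

### Proof of Theorem 1(b)

We show that $\delta_{s_0}>1$ with probability $1-o(1)$ for
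$$s_0=\Big\lceil\frac{C_1m}{\log m\log\log m}\Big\rceil,$$
where $C_1$ is a large absolute constant.

This suffices. If $m<s$ or (1) fails, then $\delta_s>1/2$ deterministically. Otherwise, for small $c$, combining (1) with $m\le cs\mathcal L(s)$ gives $m\le Ccs\log(3s)\log\log(3s)$. This forces $s\ge s_0$.

The idea is to find $d\asymp\log\log m$ frequencies at which $\xi$ is unusually large, and to excite them all with one Riesz product. Put
$$q=\lfloor(m/2)^{1/4}\rfloor,\qquad n=q^4,\qquad d=\lfloor\log_2(n/s_0)\rfloor.$$
For large $m$ we have $\log\log m\le d\le2\log\log m$. The matrix $\sqrt m\,X$ contains the submatrix $H=(\xi_{i+j})_{0\le i,j<n}$, which involves $2n-1$ distinct coordinates of $\xi$.

**Choosing the frequencies.** Let $w(t)=n^{-1}\#\{(i,j)\in[0,n)^2:i+j=t\}$, and put
$$v_a=n^{-1/2}\big(w(t)\cos(2\pi at/q)\big)_t,\qquad1\le a<q/2.$$
Then $\|v_a\|\le\sqrt2$ and $\|v_a\|_\infty\le n^{-1/2}$. Also $\|v_a-v_b\|\gtrsim1$ for $a\ne b$, since $w\ge1/2$ on at least $n/(2q)$ complete periods.

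For $M$ vectors that are $\sigma$-separated and have entries bounded by $b$, the Gaussian and Bernoulli forms of Sudakov's minoration [11, Theorems 3.18 and 4.15; 13] give
$$\mathbb E\max_v\langle v,\xi\rangle\gtrsim\min(\sigma\sqrt{\log M},\ \sigma^2/b).$$
Divide the frequencies into $5^d\le(\log m)^4$ groups of size at least $\sqrt q$. By concentration for convex Lipschitz functions, each group contains an $a$ with
$$\langle v_a,\xi\rangle\gtrsim\sqrt{\log m},\tag{14}$$
except with probability $O(m^{-c})$. So with probability $1-o(1)$, at least $5^d$ frequencies satisfy (14), and also $\sum_{t<2n-1}|\xi_t|\le2n$.

Among these frequencies, greedily choose $a_1,\dots,a_d$ having no nontrivial relation modulo $q$ with coefficients in $\{0,\pm1,\pm2\}$. This is possible because each step excludes at most $3\cdot5^{d-1}$ values.

**The test vectors.** Define
$$P(j)=\prod_{i=1}^d\big(1+\cos(2\pi a_ij/q)\big),\qquad Y(j)=\sum_{i=1}^d\cos(2\pi a_ij/q).$$
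By the choice of the $a_i$, the means over one period of $P(j)$, $Y(j)^2$ and $P(j)Y(t-j)$ are $1$, $d/2$ and $Y(t)/2$ respectively.

Regard $Y$ and $x=P/n$ as vectors indexed by $[0,n)$. Splitting each antidiagonal of $H$ into complete periods and a remainder gives
$$Y^{\top}Hx=\frac{\sqrt n}2\sum_{i=1}^d\langle v_{a_i},\xi\rangle+O(qd2^d)\gtrsim d\sqrt{n\log m}.$$
Since $\|Y\|^2=nd/2$, we obtain $\|Hx\|^2\gtrsim d\log m$.

The entries of $x$ lie in $[0,1/s_0]$ and sum to $1$. So $x$ is a convex combination of vectors $1_S/s_0$ with $|S|=s_0$. For one such $S$,
$$1+\delta_{s_0}\ge\frac{\|H1_S\|^2}{ms_0}\gtrsim\frac{s_0d\log m}{m}\ge C_1.$$
Taking $C_1$ large completes the proof. ∎

### Sharpness of Theorem 2

Take $m=L=2^n$. The normalized Walsh matrix factors as $\Psi=W_m\otimes W_{N/m}$. For $x=z\otimes e_1$ we have $(Xx)_l=g_l(W_mz)_l$, with independent standard Gaussians $g_l$, $l\in\mathbb F_2^n$.

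With probability $1-o(1)$, at least $\sqrt m$ indices satisfy $g_l^2\ge\frac12\log m$. Choose $d=\lfloor\log_2(m/s_0)\rfloor$ linearly independent such indices, and let $V$ be their span. The normalized indicator $z$ of $V^\perp$ is $s_0$-sparse, and $W_mz=2^{-d/2}1_V$. Hence
$$\|Xx\|^2\ge\tfrac12d2^{-d}\log m\gtrsim C_1.$$
Conclude using (1), exactly as above. ∎

### Sharpness of Theorem 3

Consider the Gabor system on $\mathbb F_2^n$ with Gaussian $\xi$, so that $m=2^n$ and $\mu=1$. For each multilinear polynomial $Q$ over $\mathbb F_2$ of degree at most two, put $v_Q=m^{-1/2}(-1)^Q$.

There are at least $2^{n^2/2}$ such vectors. Distinct polynomials differ on at least a quarter of the points, so the vectors are $1$-separated. By Sudakov's minoration and Gaussian concentration, with probability $1-o(1)$ some $Q$ has $\langle v_Q,\xi\rangle\gtrsim n$.

For each shift $a$, the function $Q(t+a)-Q(t)$ is affine in $t$. Hence some column with shift $a$ has inner product $\pm m^{-1/2}\langle v_Q,\xi\rangle$ with $v_Q$. Taking $s\le m$ such columns gives
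$$1+\delta_s\gtrsim\frac{s\log^2m}{m}.$$
So $m\gtrsim s\log^2m$ is necessary. ∎
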